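\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{tab}[equation]{Table}
\numberwithin{equation}{section}
\def\a{\alpha}
\def\b{\beta}
\def\w{\wedge}
\def\ot{\otimes}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathcal F}}
\def\ext{\operatorname{Ext}}
\def\Kb{{\overline K}}

\begin{document}
\title[Embedding codimension of framed bordism classes]
{The embedding codimension of framed bordism classes is unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Embeddings, framed manifolds, exotic spheres, transfer}
\thanks{2020 {\it Mathematics Subject Classification}: 57R40, 55Q45, 55R12.}

\begin{abstract}
Eccles filtered the stable homotopy groups of spheres by the least codimension in which a representing framed manifold embeds smoothly in Euclidean space. We show that this filtration is infinite. For every prime $p\ge5$, the least codimension for the class $\b_{p+1}$ is exactly $2p+3$, and the exotic sphere which represents this class has embedding codimension exactly $2p+4$. The obstruction comes from extending the cyclic symmetry of a $p$-fold smash power to a circle action, and it is evaluated in $BP$-homology.
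\end{abstract}
\maketitle

\section{Main theorems}\label{intro}
For $\a\in\pi_n^s$, let $c(\a)$ be the least $c$ such that $\a$ is represented by a closed, stably framed manifold which embeds in $\R^{n+c}$. All embeddings are smooth, and their normal bundles need not be trivial. Our two results are both best possible.

\begin{thm}\label{mainthm}
Let $p\ge5$ be prime and $n=2p(p-1)(p+2)-2$. Then $\b_{p+1}\in\pi_n^s$ is represented by a framed manifold which embeds in $\R^{n+2p+3}$, and by none which embeds in $\R^{n+2p+2}$. That is, $c(\b_{p+1})=2p+3$.
\end{thm}

\begin{thm}\label{thm2}
With the same $p$ and $n$, let $M_p$ be the homotopy $n$-sphere which has a framing representing $\b_{p+1}$. Then $M_p$ embeds in $\R^{n+2p+4}$ but not in $\R^{n+2p+3}$.
\end{thm}

The $\b_s$ are the elements of order $p$ constructed by Smith (\cite{Sm}). The sphere $M_p$ exists and is unique by \cite{KM}, because $\b_{p+1}$ has odd order and $n$ is even. Letting $p$ vary in Theorem \ref{mainthm} shows that no fixed codimension suffices for all framed bordism classes.

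\begin{cor}\label{cor}
The function $c$ is unbounded on $\pi_*^s$. For infinitely many $n$ there is $\a\in\pi_n^s$ with $c(\a)>(4n)^{1/3}$.
\end{cor}

Theorem \ref{mainthm} is proved in Section \ref{sec2}, apart from an Ext calculation which occupies Section \ref{sec4}. Theorem \ref{thm2} is deduced in Section \ref{sec3}.

Here is what was known about the problem. The filtration of $\pi_*^s$ by $c$ was introduced by Eccles (\cite{Ec}). If $\a$ desuspends to $S^c$, then $c(\a)\le c$. The converse is far from true, since every element in the image of $J$ is represented by a standard sphere. A framed manifold which embeds in codimension 2 bounds a Seifert hypersurface, and so is obtained by reframing a framed boundary. Its class then lies in the image of the bistable $J$-homomorphism $\pi_*^s(SO)\to\pi_*^s$. Hence the following result gives $c(\b_{p+1})\ge3$.

\begin{thm} $(\cite{Kn})$\label{knapp}
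If $p\ge5$, then $\b_{p+1}$ is not in the image of the bistable $J$-homomorphism.
\end{thm}

We know of no earlier lower bounds for $c$ which tend to infinity. More is known about particular framed manifolds, although a nonembedding theorem for one manifold says nothing about the others in its bordism class. Table \ref{tabl} compares these results with ours. In addition, Mahowald (\cite{Ma}) reported an unpublished argument of a student, according to which the homotopy spheres associated to $\eta_j$ require a codimension of about half their dimension.

\begin{center}
\begin{minipage}{5in}
\begin{tab}\label{tabl}{\bf Embedding codimension of framed manifolds}
\begin{center}\upshape\small
\begin{tabular}{l|l|l}
manifolds&codim.&ref\\
\hline
exotic spheres in $bP_{n+1}$&$2$&\cite{Ke}\\
an exotic $2^j$-sphere, $j\ge3$&$\ge4$&\cite{HLS}, \cite{KK}\\
14-connected $N^{30}$, Kervaire invariant 1&$\ge7$&\cite{ACR}\\
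30-connected $N^{62}$, Kervaire invariant 1&$\ge22$&\cite{ACR}\\
the sphere $M_p$&$2p+4$&Thm.~\ref{thm2}\\
\hline
every representative of $\b_{p+1}$&$\ge3$&\cite{Kn}\\
best representative of $\b_{p+1}$&$2p+3$&Thm.~\ref{mainthm}
\end{tabular}
\end{center}
\end{tab}
\end{minipage}
\end{center}

\medskip
Corollary \ref{cor} uses infinitely many primes. We do not decide whether $c$ is unbounded on the $p$-component of $\pi_*^s$ for a fixed $p$.

\section{Proof of Theorem \ref{mainthm}}\label{sec2}
We fix a prime $p\ge5$ and set
$$q=2(p-1),\qquad m=p^2+2p,\qquad n=qm-2.$$
Spectra and stable homotopy groups are localized at $p$. For a $BP_*BP$-comodule $K$, we write $\ext^{s,t}(K)$ for $\ext^{s,t}_{BP_*BP}(BP_*,K)$.

We say that $\a\in\pi_n^s$ is {\it carried in codimension $c$} if there exist
\begin{itemize}
\item a $c$-plane bundle $\xi$ over a finite complex $B$,
\item a trivialization $f:\xi\oplus\R^{N-c}\to B\times\R^N$, and
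\item a map of spaces $\kappa:S^{n+c}\to B^\xi$ into the Thom space,
\end{itemize}
such that $\a$ is the stable class of
\begin{equation}\label{phi}
\phi:S^{n+N}\xrightarrow{\kappa\w1}B^\xi\w S^{N-c}\xrightarrow{f}B_+\w S^N\to S^N.
\end{equation}
A framed manifold embedded in $\R^{n+c}$ supplies such data, with $\xi$ the normal bundle and $\kappa$ the collapse map.

Let $T$ be the circle group, $C$ its subgroup of order $p$, and $L$ its standard complex representation. Put
$$W=L\oplus L^2\oplus\cdots\oplus L^{(p-1)/2},$$
so that $\R\oplus W$ restricts to the real regular representation $\R^p$ of $C$. For a virtual representation $V$, let $BT^V$ and $BC^V$ be the Thom spectra. Since $T/C$ is the unit sphere in $L^p$, there is a cofibration of $T$-spectra
$$S^{-L^p}\to S^0\to D(T/C_+)\simeq\Sigma^{-1}T/C_+.$$
Smashing with $S^{V+1}$ and taking homotopy orbits gives a cofibration
\begin{equation}\label{cof}
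\Sigma BT^V\xrightarrow{\ \tau\ }BC^V\xrightarrow{\ \partial\ }\Sigma^2BT^{V-L^p}.
\end{equation}
It is natural for inclusions of representations, and $\tau$ is the transfer. Likewise the transfer $\tau_T:\Sigma BT_+\to S^0$ has cofiber
$$P=\Sigma^2BT^{-L}=\Sigma^2CP_{-1}^\infty.$$
Let $i:S^0\to P$ be the bottom cell, and $\tau_C:BC_+\to S^0$ the transfer for $C$. The lower bound rests on two propositions.

\begin{prop}\label{circle}
If $\a\in\pi_n^s$ is carried in codimension $c$, then there is $h\in\pi_n^s(BC_+)$ with $\tau_C(h)=\a$ whose image in $\pi_n^s(BC^{cW})$ lies in the image of $\tau$.
\end{prop}

\begin{prop}\label{inj}
The homomorphism $i_*:\ext^{2,qm}(BP_*)\to\ext^{2,qm}(BP_*P)$ is injective.
\end{prop}

We first derive the theorem from them. By \cite[Theorem 2.6]{MRW}, $\ext^2(BP_*)$ is generated by classes $\b_{s/j,k}$ in internal degree $q((p+1)s-j)$. Here $j=1$ if $p\nmid s$, and $1\le j\le p^e+p^{e-1}-1$ if $p^e$ exactly divides $s$ with $e\ge1$. If $p+2\le s<p^2$, then $j\le p$, and if $s\ge p^2$, then $j<2s$. In both cases $(p+1)s-j>m$. Therefore
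\begin{equation}\label{gap}
\ext^{2,t}(BP_*)=\begin{cases}\Z/p&t=qm\\ 0&q(m-p-1)<t<qm.\end{cases}
\end{equation}
The generator in degree $qm$ detects Smith's element $\b_{p+1}$.

Suppose that $\b_{p+1}$ is carried in codimension $c=2p+2$, and choose $h$ as in Proposition \ref{circle}. Let $R=\Sigma^2BT^{-L^p}$. As $\tau_T=\tau_C\circ\tau$, there is a map of cofibrations
$$\begin{CD}\Sigma BT_+@>\tau>>BC_+@>\partial>>R\\
@| @VV\tau_CV @VV\iota V\\
\Sigma BT_+@>\tau_T>>S^0@>i>>P.\end{CD}$$
Thus $\iota_*(\partial h)=i_*(\b_{p+1})$. The bottom cell of $R$ is the image of the 0-cell of $BC_+$, so $\iota$ restricts to $p\cdot i$ on it.

Let $R'$ be the fiber of $R\to\Sigma^2BT^{cW-L^p}$. In cohomology this map is multiplication by the Euler class of $cW$, which generates $H^{c(p-1)}(BT;\Z_{(p)})$. Since $c(p-1)=q(p+1)$, the spectrum $R'$ has one cell in each even dimension from $0$ to $q(p+1)-2$. By Proposition \ref{circle} and the naturality of (\ref{cof}), $\partial h$ comes from a class $\omega\in\pi_n(R')$.

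For a spectrum with even cells, Ext vanishes in odd internal degrees. So no Adams--Novikov differential hits $\ext^{2,n+2}$, and a class in $\pi_n$ with trivial $BP$-Hurewicz image has a natural invariant in that group. This applies to $\omega$, because $BP_*R'$ is torsion-free and $\pi_n(R')\ot\Q=0$. By (\ref{gap}) and induction over the cells, all of $\ext^{2,qm}(BP_*R')$ comes from the $\Z/p$ on the bottom cell, and hence maps to zero in $\ext^{2,qm}(BP_*P)$. But the invariant of $\omega$ maps to that of $i_*(\b_{p+1})$, which is nonzero by Proposition \ref{inj}. This contradiction shows that
\begin{equation}\label{not}
\b_{p+1}\text{ is not carried in codimension }2p+2,
\end{equation}
and in particular that $c(\b_{p+1})\ge2p+3$.

The opposite inequality follows from the Pontryagin--Thom construction and the next lemma. For the corresponding question on the $E_2$-term, see \cite{BCR}.

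\begin{lem}\label{desusp}
Each $\b_s$ is the stable class of a map into $S^{2p+3}$.
\end{lem}
\begin{proof}
Let $c=2p+3$. Let $X$ be a simply-connected finite complex whose suspension spectrum is $\Sigma^{pq-2}V(1)$. It has cells in dimensions $pq-2$, $pq-1$, $(p+1)q-1$, and $(p+1)q$, and its reduced homology is $p$-torsion. Smith's self-map gives stable maps $g:\Sigma^{(p+1)q}X\to X$ and $e:X\to S^0$, and $\b_s$ is the restriction of $e\circ g^{s-1}$ to the bottom cell. It is enough to realize $\Sigma^ce$ and $\Sigma^cg$ by maps of spaces.

By Serre's theorem on the double suspension, $\pi_j(QS^{2r+1},S^{2r+1})$ is finite of order prime to $p$ for $j\le2p(r+1)-3$. With $r=p+1$, this range is $j\le2p^2+4p-3$. As $\Sigma^cX$ has dimension $2p^2+2p+1$, the obstructions to compressing $\Sigma^cX\to QS^c$ into $S^c$ lie in zero groups.

The space $Y=\Sigma^cX$ is $2p^2$-connected, and the domain of $\Sigma^cg$ has dimension $4p^2+2p-1$, well inside the metastable range. By the generalized EHP sequence (\cite{Mi}), the only obstruction to realizing $\Sigma^cg$ is its Hopf invariant, a stable map into the quadratic construction $D_2Y$. Write $Y=\Sigma Y'$. This invariant is the composite of the suspended Hopf invariant of $\Sigma^{c-1}g$ with the natural map $\Sigma D_2Y'\to D_2\Sigma Y'$. The latter map is null on $\Sigma Y'\w Y'$, since the diagonal $S^1\to S^1\w S^1$ is null. It is therefore stably null, because $Y'\w Y'\to D_2Y'$ has a stable section when 2 is invertible.
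\end{proof}

It remains in this section to prove Proposition \ref{circle}. The class $h$ is a Hopf invariant, defined by a power operation in the manner of Segal (\cite{Se}) and Crabb (\cite{Cr}). The point is that the linear structure of $\xi$ enlarges its symmetry from $C$ to $T$. We use genuine equivariant stable homotopy groups as in \cite{LMS}, and write $a$ for the inclusion $S^0\to S^W$.

\begin{proof}[Proof of Proposition \ref{circle}]
With $\phi$ as in (\ref{phi}), the smash power $\phi^{\w p}$ is a $C$-map
$$S^{(n+N)(1+W)}\to S^{N(1+W)}.$$
It represents a stable $C$-map $\mu:S^{n+nW}\to S^0$ whose geometric fixed-point class is $\a$. We also regard $\a$ as an equivariant class, with trivial action.

For each $k\ge0$, there is an exact sequence
\begin{equation}\label{tD}
0\to\pi_n^s(BC^{kW})\to\pi_n^C(S^{kW})\to\pi_n^s\to0,
\end{equation}
in which the first group is identified with $\pi_n^C(EC_+\w S^{kW})$ and the last map takes geometric fixed points. It is short exact because multiplication by $a^k$ splits the fixed-point map in every degree. Define $h\in\pi_n^s(BC_+)$ to be the class which maps to $\a-a^n\mu$. Forgetting the action sends $a$ to $0$, and is given by $\tau_C$ on $\pi_n^s(BC_+)$. Thus $\tau_C(h)=\a$.

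The class $a^{n+c}\mu\in\pi_n^C(S^{cW})$ is represented by the restriction of $\phi^{\w p}$ along
$$\Delta\w1:S^{n+c}\w(S^{N-c})^{\w p}\to(S^{n+c})^{\w p}\w(S^{N-c})^{\w p}.$$
Since $\kappa$ is a map of spaces, $\kappa^{\w p}\circ\Delta=\Delta\circ\kappa$. Hence this restriction is the composite
\begin{equation}\label{lin}
S^{n+c}\w S^{(N-c)(1+W)}\xrightarrow{\kappa\w1}B^\xi\w S^{(N-c)(1+W)}\to S^{N(1+W)},
\end{equation}
where the second map is induced over $b\in B$ by the linear injection
$$\xi_b\oplus\bigl(\R^{N-c}\ot(\R\oplus W)\bigr)\subset(\xi_b\oplus\R^{N-c})\ot(\R\oplus W)
\xrightarrow{f_b\ot1}\R^N\ot(\R\oplus W).$$
This injection commutes with the action of $T$ on $W$. So (\ref{lin}) defines a class $\epsilon\in\pi_n^T(S^{cW})$ which restricts to $a^{n+c}\mu$. Since $W^C=0$, the map which (\ref{lin}) induces on $C$-fixed points is $\phi$, with trivial action of $T/C$.

Let $\F$ be the family of closed subgroups of $T$ which do not contain $C$; these are the finite subgroups of order prime to $p$. By \cite[II.9]{LMS}, there is an exact sequence
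$$\pi_n^T(E\F_+\w S^{cW})\to\pi_n^T(S^{cW})\to\pi_n^{T/C}(S^0),$$
whose second map takes geometric $C$-fixed points. Therefore $a^c\a-\epsilon$ lifts to a class $z$ in the first group. As a $C$-space, $E\F$ is $EC$. The restriction of $z$ to $C$ maps to $a^c(\a-a^n\mu)$, and so by (\ref{tD}) it is the image of $h$ in $\pi_n^s(BC^{cW})$.

Finally, $z$ comes from $\pi_n^T(U)$, where $U=Z_+\w S^{cW}$ for some finite $T$-subcomplex $Z$ of $E\F$. The norm maps (see \cite[I.4]{NS}) fit into a commutative square
$$\begin{CD}\Sigma U_{hT}@>>>U^{hT}\\ @V\text{transfer}VV @VV\text{restriction}V\\ U_{hC}@>>>U^{hC}.\end{CD}$$
Both rows are equivalences, by induction over the cells of $Z$, since its isotropy groups have order prime to $p$ and $U$ is $p$-local. So the restriction of $z$, viewed in $\pi_n^C(U)=\pi_n(U_{hC})$, is a transfer from $\pi_n(\Sigma U_{hT})$. Mapping $Z$ to a point gives the result.
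\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $M=M_p$, and suppose that $M$ embeds in $S^{n+c+1}$, where $c=2p+2$. Let $\zeta$ be the normal bundle and $\kappa:S^{n+c+1}\to M^\zeta$ the collapse map. We will show that $\b_{p+1}$ is carried in codimension $c$, contrary to (\ref{not}).

The complement $E$ of an open tubular neighborhood is simply connected. By Alexander duality, a fiber of the sphere bundle $S(\zeta)$ includes into it as a homotopy equivalence. Thus $r:S(\zeta)\subset E\simeq S^c$ is a fiber homotopy trivialization, and $S(\zeta)$ has a section $s$ with $r\circ s$ null-homotopic. This section splits $\zeta$ as $\xi\oplus\R$, and $r$ factors up to homotopy through a map
$$r':M^\xi=S(\zeta)/s(M)\to S^c$$
of degree 1 on the bottom cell. Hence $M^\xi\simeq S^c\vee S^{n+c}$. We may choose $\kappa':S^{n+c}\to M^\xi$ which has the same degree on the top cell as $\kappa$ and satisfies $r'\circ\kappa'\simeq0$.

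Under the identification $M^\zeta=\Sigma M^\xi$, the map $\Sigma r'$ is, up to sign, the last map in the cofibration sequence
$$E\to S^{n+c+1}\xrightarrow{\kappa}M^\zeta\to\Sigma E.$$
So $\Sigma r'\circ\kappa\simeq0$. A stable homotopy class of $M^\zeta$ is determined by its image under $\Sigma r'$ and its projection to the top cell. Therefore $\kappa$ and $\Sigma\kappa'$ are stably homotopic. With the given stable framing of $M$, the pair $(\xi,\kappa')$ then carries $\b_{p+1}$, which is the desired contradiction.

For the embedding, let $G_k$ be the monoid of degree-1 self-maps of $S^{k-1}$. We use Levine's exact sequence (\cite{Le}). For $k\ge3$ and $n\ge5$, it says that an element of $\pi_n(G_k)$ with trivial surgery obstruction is realized by a homotopy $n$-sphere embedded in $S^{n+k}$ with framed normal bundle. The framed bordism class of that sphere is, up to sign, the image of the element in $\pi_n(G)=\pi_n^s$.

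By Lemma \ref{desusp}, $\b_{p+1}$ comes from an element of $p$-power order in $\pi_n(\Omega^{2p+3}S^{2p+3})$, and hence from one in $\pi_n(G_{2p+4})$. Since $n\equiv2$ mod 4, its surgery obstruction lies in $\Z/2$ and so vanishes. The resulting homotopy sphere in $S^{n+2p+4}$ is diffeomorphic to $M$, because $bP_{n+1}=0$ (\cite{KM}).
\end{proof}

\section{Evaluation of the algebraic transfer}\label{sec4}
Proposition \ref{inj} says that $\b_{p+1}$ is not in the image of the circle transfer even on the $E_2$-term. That it is not in the image in homotopy is part of Knapp's Theorem \ref{knapp}. We need the algebraic statement, and give a direct proof by counting primitives. For the study of the transfer through primitives, see \cite{Kn} and \cite{B+}. In this section $\nu(-)$ is the exponent of $p$.

The $2N$-skeleton of $P$ is Spanier--Whitehead dual to $CP_{-N}^0$. Hence
$$BP_*P=BP_*((x))/xBP_*[[x]],$$
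where $x$ is the Euler class of $L$, and the coaction is the multiplicative one. Put $y=x^{p-1}$. A comodule splits according to degree mod $q$, so only the summand
$$K=BP_*\{1,y^{-1},y^{-2},\ldots\}$$
concerns us. Here $y^{-k}$ has degree $qk$, and $1$ is the bottom cell. Let $\Kb=K/BP_*\cdot1$. By the long exact sequence, Proposition \ref{inj} holds if $\ext^{1,qm}(K)\to\ext^{1,qm}(\Kb)$ is onto. This is immediate from the following two lemmas.

\begin{lem}\label{upper}
The group $\ext^{1,qm}(\Kb)$ has order at most $p^{p+2}$.
\end{lem}

\begin{lem}\label{lower}
The image of $\ext^{1,qm}(K)$ in $\ext^{1,qm}(\Kb)$ has order at least $p^{p+2}$.
\end{lem}

Both proofs use the same rational class. Let $w=(p-1)m$. Since $\log x$ is primitive, the primitives of degree $qm$ in $K\ot\Q$, and in $\Kb\ot\Q$, are spanned by the class of $(w-1)!\,(\log x)^{-w}$. We write this class as
$$F=\sum_{k=0}^ma_ky^{-k},\qquad a_k\in BP_{q(m-k)}\ot\Q.$$
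The base-$p$ expansions
\begin{equation}\label{digits}
w-1=p^3+(p-3)p+(p-1),\qquad m-1=p^2+p+(p-1)
\end{equation}
give $\nu((w-1)!)=m-2$ and $\nu((m-1)!)=p+2$. The $v_i$ below are the Hazewinkel generators.

\begin{lem}\label{coef}
For $k\ge1$, $a_k$ lies in $BP_*$. Moreover:
\begin{enumerate}
\item mod $p$, $a_1$ is a unit times $v_1^{m-1}$, and $a_k\equiv0$ for $k\ge2$;
\item mod $p^{p+1}$, $a_k$ is divisible by
$$\begin{cases}v_1^{m-p-2}&k=1\\ p^{k-2}v_1^{m-k}&2\le k\le p\\ p^pv_1^{m-p-1}&k=p+1,\end{cases}$$
and $a_k\equiv0$ for $k\ge p+2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $d_i=(p^i-1)/(p-1)$, and write $\log x=x\,\ell(y)$ with $\ell(y)=\sum l_iy^{d_i}$. Then $a_k$ is $(w-1)!$ times the coefficient of $y^{m-k}$ in $\ell^{-w}$. The recursion $pl_i=\sum_{j<i}l_jv_{i-j}^{p^j}$ shows that $\ell$ has coefficients in
$$S=\Z_{(p)}[v_1/p,v_2/p,\ldots].$$
As $p$ divides $w$, the series $\ell^{-w}$ is congruent mod $pS$ to a series in $y^p$. A monomial $\prod v_i^{r_i}$ in $a_k$ satisfies $\sum r_id_i=m-k$, and $p$ divides $m$. It follows that its coefficient has $p$-exponent at least
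\begin{equation}\label{est}
\sum_{i\ge2}r_i(d_i-1)+\begin{cases}k-1&\text{if }p\nmid k\\ k-2&\text{if }p\mid k.\end{cases}
\end{equation}
Since $d_2-1=p$ and $d_i-1>p$ for $i>2$, this proves everything except that the coefficient of $v_1^{m-1}$ in $a_1$ is a unit.

For that we may set $v_i=0$ for $i\ge2$. Then $l_i=v_1^{d_i}/p^i$ lies in $p^2S$ for $i\ge2$. So mod $p$ the coefficient in question is
$$(w-1)!\,p^{-(m-1)}\binom{-w}{m-1}.$$
Adding the two numbers in (\ref{digits}) involves exactly one carry. Hence the binomial coefficient has $p$-exponent 1, and the product is a unit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
Let $\Kb_j\subset\Kb$ be spanned by $y^{-1},\ldots,y^{-j}$. For reasons of degree, $\ext^{1,qm}(\Kb)=\ext^{1,qm}(\Kb_m)$. For $j>0$, the group $\ext^{1,qj}(BP_*)$ is cyclic of order $p^{1+\nu(j)}$ (\cite[Theorem 2.2]{MRW}). Filtering by cells, we find that $\ext^{1,qm}(\Kb_{m-2})$ has order at most $p^e$, where
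$$e=\sum_{j=2}^{m-1}(1+\nu(j))=m+p.$$

The next cell contributes nothing. An element of $\ext^{1,qm}(\Kb_{m-1})$ is an extension $E$ of comodules, obtained by adjoining a free generator $z$ of degree $qm$. On $E/(p,v_1,v_2,\ldots)E$, let $\theta$ be the operation dual to $t_1$. Up to sign it is the reduced power $P^1$, so $\theta^p=0$ and $\theta(y^{-k})=\pm ky^{-k+1}$. If $E$ projected nontrivially to $\ext^{1,q}(BP_*)=\Z/p\{t_1\}$ on the top cell, then $\theta z$ would be a unit times $y^{-(m-1)}$. Since $p$ divides $m$, we would have $\theta^pz\ne0$, which is impossible. Thus $\ext^{1,qm}(\Kb_{m-1})$ also has order at most $p^{m+p}$.

Lastly, consider the exact sequence
$$\ext^{0,qm}(\Kb_m)\to\Z_{(p)}\to\ext^{1,qm}(\Kb_{m-1})\to\ext^{1,qm}(\Kb_m)\to0.$$
By Lemma \ref{coef}, the image of $F$ in $\Kb\ot\Q$ is integral and not divisible by $p$, so it generates the first group. It maps to $a_m=(w-1)!$, which has $p$-exponent $m-2$. The last group therefore has order at most $p^{(m+p)-(m-2)}$.
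\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
For both $K$ and $\Kb$, the group $\ext^1$ is the group of primitives with $\Q/\Z_{(p)}$ coefficients, modulo the image of the rational primitives. We will construct two primitives $f_1$ and $f_2$ of degree $qm$ in $K\ot\Q/\Z_{(p)}$.

Write the $p$-series as
$$[p](x)=x\,(p+v_1yA),\qquad A=A(y)=\sum A_jy^j.$$
Then $A_0=1-p^{p-1}$, and $v_1A_j\in BP_*$ for all $j$. For $j<p$ we have $A_j\in BP_*$, since $v_2$ has degree $q(p+1)$. Thus $A$ is a unit in the ring $\Lambda$ of power series in $y$ whose $j$th coefficient lies in $v_1^{-\lfloor j/p\rfloor}BP_*$.

The element $[p](x)$ is invertible in $(v_1^{-1}BP_*/p^N)((x))$ for every $N$. So $x\mapsto[p](x)$ defines an endomorphism $\sigma$ of this ring which fixes the coefficients and preserves the series with only positive powers of $x$. It commutes with the coaction, because on power series it is induced by the self-map of $BT$ which classifies $L^p$. Hence $\sigma$ induces a comodule endomorphism of $v_1^{-1}K\ot\Q/\Z_{(p)}$. Define primitives
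$$f_1=\sigma(F/p^{p+1}),\qquad f_2=\sigma^2(F/p).$$
We claim that they lie in the subcomodule $K\ot\Q/\Z_{(p)}$, that is, that no negative power of $v_1$ occurs in them. The term $a_0$ is fixed by $\sigma$ and can be ignored.

For $f_1$, we must examine the terms of $a_k\sigma(y)^{-k}$ mod $p^{p+1}$ in which $y$ has nonpositive exponent. We have
\begin{equation}\label{exp}
\sigma(y)^{-k}=\sum_{j\ge0}\binom{-(p-1)k}{j}\,p^j\,(v_1A)^{-(p-1)k-j}\,y^{-pk-j}.
\end{equation}
Since the powers of $A$ lie in $\Lambda$, the relevant terms of the $j$th summand have at most $v_1^{pk+j+\lfloor j/p\rfloor}$ in the denominator. By Lemma \ref{coef}(2), there are three cases.
\begin{enumerate}
\item If $k=1$, only $j\le p$ matters. The exponent in the denominator is at most $2p+1\le m-p-2$.
\item If $2\le k\le p$, only $j\le p+2-k$ matters. The exponent is at most $p^2+p+3-k\le m-k$.
\item If $k=p+1$, only $j=0$ matters, and $a_k\sigma(y)^{-k}$ is a multiple of
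$$p^p\,v_1^p\,y^{-p^2-p}\,A\cdot A^{-p^2}.$$
Mod $p$ and through degree $p^2+p$ in $y$, we have $A^{p^2}\equiv1+A_1^{p^2}y^{p^2}$. So $A^{-p^2}$ contributes no denominator, and $A$ contributes at most $v_1$.
\end{enumerate}
This proves the claim for $f_1$.

For $f_2$ we work mod $p$, where only $a_1$ survives. Now $\sigma(y)\equiv y^p(v_1A)^{p-1}$, which lies in $y^pBP_*[[y]]$. Hence $A(\sigma(y))$ is a unit in $\Lambda/p$, and
\begin{equation}\label{sig2}
\sigma^2(y)^{-1}\equiv v_1^{1-p^2}\,y^{-p^2}\,\bigl(A(y)^pA(\sigma(y))\bigr)^{1-p}.
\end{equation}
The relevant terms have at most $v_1^{p^2-1+p}$ in the denominator, and $p^2-1+p\le m-1$. This proves the claim for $f_2$.

Now pass to $\Kb\ot\Q/\Z_{(p)}$, and let $D\approx\Z/p^\infty$ be the image of the rational primitives. By Lemma \ref{coef}(1), (\ref{exp}), and (\ref{sig2}), the elements $F/p$, $p^pf_1$, and $f_2$ have order $p$, and have poles in $y$ of orders exactly $1$, $p$, and $p^2$. They are therefore linearly independent over $\Z/p$. It follows that $D$, $f_1$, and $f_2$ generate a direct sum
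$$D\oplus\Z/p^{p+1}\oplus\Z/p.$$
So $f_1$ and $f_2$ generate a subgroup of order $p^{p+2}$ in $\ext^{1,qm}(\Kb)$, and both come from $\ext^{1,qm}(K)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACR} P.~M.~Akhmetiev, M.~Cencelj, and D.~Repov\v s, {\em The Arf--Kervaire invariant of framed manifolds as an obstruction to embeddability}, arXiv:0804.3164.
\bibitem{B+} A.~Baker, D.~Carlisle, B.~Gray, S.~Hilditch, N.~Ray, and R.~Wood, {\em On the iterated complex transfer}, Math. Z. {\bf 199} (1988) 191--207.
\bibitem{BCR} M.~Bendersky, E.~B.~Curtis, and D.~C.~Ravenel, {\em The EHP sequence in $BP$ theory}, Topology {\bf 21} (1982) 373--391.
\bibitem{Cr} M.~C.~Crabb, {\em $\Z/2$-homotopy theory}, London Math. Soc. Lecture Note Ser. {\bf 44} (1980).
\bibitem{Ec} P.~J.~Eccles, {\em Filtering framed bordism by embedding codimension}, J. London Math. Soc. (2) {\bf 19} (1979) 163--169.
\bibitem{HLS} W.-C.~Hsiang, J.~Levine, and R.~H.~Szczarba, {\em On the normal bundle of a homotopy sphere embedded in Euclidean space}, Topology {\bf 3} (1965) 173--181.
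\bibitem{Ke} M.~A.~Kervaire, {\em On higher dimensional knots}, Differential and Combinatorial Topology, Princeton Univ. Press (1965) 105--119.
\bibitem{KM} M.~A.~Kervaire and J.~W.~Milnor, {\em Groups of homotopy spheres, I}, Ann. of Math. {\bf 77} (1963) 504--537.
\bibitem{Kn} K.~Knapp, {\em On the bi-stable $J$-homomorphism}, Algebraic Topology, Aarhus 1978, Lecture Notes in Math. {\bf 763} (1979) 13--22.
\bibitem{KK} B.~Knudsen and A.~Kupers, {\em Embedding calculus and smooth structures}, arXiv:2006.03109.
\bibitem{Le} J.~Levine, {\em A classification of differentiable knots}, Ann. of Math. {\bf 82} (1965) 15--50.
\bibitem{LMS} L.~G.~Lewis, J.~P.~May, and M.~Steinberger, {\em Equivariant stable homotopy theory}, Lecture Notes in Math. {\bf 1213} (1986).
\bibitem{Ma} M.~Mahowald, message to the algebraic topology discussion list, February 5, 2001, \verb|www.lehigh.edu/~dmd1/ar25|.
\bibitem{Mi} R.~J.~Milgram, {\em Unstable homotopy from the stable point of view}, Lecture Notes in Math. {\bf 368} (1974).
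\bibitem{MRW} H.~R.~Miller, D.~C.~Ravenel, and W.~S.~Wilson, {\em Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. {\bf 106} (1977) 469--516.
\bibitem{NS} T.~Nikolaus and P.~Scholze, {\em On topological cyclic homology}, Acta Math. {\bf 221} (2018) 203--409.
\bibitem{Se} G.~Segal, {\em Operations in stable homotopy theory}, New Developments in Topology, London Math. Soc. Lecture Note Ser. {\bf 11} (1974) 105--110.
\bibitem{Sm} L.~Smith, {\em On realizing complex bordism modules}, Amer. J. Math. {\bf 92} (1970) 793--856.
\end{thebibliography}
\end{document}
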